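\documentclass[11pt,reqno]{extarticle}
\usepackage{amsmath,amsthm,amssymb,mathtools,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dE}{\dot{\mathbb{E}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
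\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\title{A universal non-Gaussian limit for reaction-diffusion equations with random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\frac12\Delta u-t^\beta|u|^{p-1}u$ on $\R^d$, with symmetric short-range random initial data, in the regime where the reaction remains relevant on all scales. In two dimensions, a change of unknown turns it into one of the scaling-critical equations of Castillo and Dunlap, with no logarithmic attenuation. When $p>2$ and the distance from the marginal case is small but fixed, we prove that the rescaled solution converges in law to a self-similar non-Gaussian field that does not depend on the initial law. This is a renormalization group fixed point of Wilson--Fisher type, and it attracts data of arbitrary size. In a larger, non-perturbative range of parameters, we find the decay rate of the solution and show that it becomes independent of the initial noise, with a strict improvement of the Fisher--Huse bound.
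\end{abstract}

\tableofcontents

\section{Introduction}

We consider, for $x\in\R^d$, $p>1$ and $\beta>-1$, the problem
\begin{equation}\label{eq:main}
\begin{cases}
\partial_tu=\frac12\Delta u-t^\beta f(u),\qquad f(u)\coloneqq|u|^{p-1}u;\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $u_0$ is a random field with short-range dependence, such as a mollification of a spatial white noise $\eta$. Put
\[
\alpha\coloneqq\frac{1+\beta}{p-1},\qquad \kappa\coloneqq\alpha-\frac d4,\qquad u^{(r)}(t,x)\coloneqq r^{2\alpha}u(r^2t,rx).
\]
The equation is invariant under $u\mapsto u^{(r)}$. The reaction alone would make $u$ decay like $t^{-\alpha}$, and the diffusion alone like $t^{-d/4}$. Thus the reaction is irrelevant on large scales if $\kappa<0$, marginal if $\kappa=0$, and relevant if $\kappa>0$.

Two cases are of particular interest. When $\beta=0$, we have the heat equation with absorption, and $\kappa>0$ means $p<1+4/d$. When $d=2$, the function $\tilde u=t^\kappa u$ solves
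\begin{equation}\label{eq:CD}
\partial_t\tilde u=\tfrac12\Delta\tilde u-t^{-3/2}F(t^{1/2}\tilde u),\qquad F(w)=f(w)-\kappa w.
\end{equation}
This is the scaling-critical equation \cite[(1.1)]{CD} of Castillo and Dunlap, with $\mathfrak m=0$. Multiplying $\tilde u$ by a constant replaces $F$ by $\kappa(f(w)-w)$, so $\kappa$ plays the role of the coupling constant.

The scaling limits found in earlier work on these problems are Gaussian. Gabriel, Rosati, and Zygouras \cite{GRZ}, following Hairer, L\^e, and Rosati \cite{HLR}, studied the two-dimensional Allen--Cahn equation with white noise mollified at scale $\eps$ and coupling constant of order $1/\log\eps^{-1}$. Castillo and Dunlap \cite{CD} extended their result to a large class of reaction terms. They showed that the solution is close in $L^2(\PP)$ to the Gaussian solution of a McKean--Vlasov equation driven by the same noise. In both works, the number of scales is comparable to the inverse of the coupling constant. Piernot and Ying \cite{PY} treated the cubic equation in $d\ge3$, where $\kappa<0$, and obtained a Gaussian limit whose variance depends on the microscopic model. Solution theories for subcritical random data, such as \cite{CM}, are local in time.

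Here we take $\kappa>0$ fixed and pass through infinitely many scales. By analogy with the work of Wilson and Fisher \cite{WF}, one expects a non-Gaussian fixed point that is close to a Gaussian when $\kappa$ is small. Such fixed points have been constructed for hierarchical and long-range equilibrium models \cite{BS,BMS}. For \eqref{eq:main} with $\beta=0$, nonlinear self-similar profiles are known for deterministic, localized data \cite{BPT,BK}, where the threshold is $p=1+2/d$. We know of no earlier result of this kind for stationary random data.

\begin{definition}\label{def:adm}
The initial data is \emph{admissible} if $u_0(x)=\sum_{i\in\Z^d}\omega_i(x-i)$, where the $\omega_i$ are i.i.d.\ random bounded functions, supported in a deterministic ball of radius $R_0\ge1$ about the origin, whose law $\nu$ has the following properties.
\begin{enumerate}
\item It is invariant under $\omega\mapsto-\omega$, and it is not concentrated at $0$.
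\item It is associated: any two bounded, continuous, increasing functionals of $\omega_0\in L^1(\R^d)$ have nonnegative covariance.
\end{enumerate}
In this case we also call $\nu$ admissible.
\end{definition}

Let $\zeta\ge0$ be a nonzero smooth function with compact support. Then $u_0=\zeta*\eta$ is admissible: split $\eta$ over unit cubes, and use that increasing functions of independent variables are associated \cite{EPW}. So is $u_0=\sum_i\xi_i\zeta(\cdot-i)$, for any nonzero symmetric i.i.d.\ real variables $\xi_i$. No smallness or moment condition is imposed. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $d\ge1$ and a compact interval $I\subset(2,\infty)$. There are $\kappa_0,c>0$ such that, whenever $p\in I$ and $0<\kappa\le\kappa_0$, there is a continuous random field $U$ on $(0,\infty)\times\R^d$ with the following properties.
\begin{enumerate}
\item For every admissible $u_0$, the field $u^{(r)}$ converges in law to $U$ as $r\to\infty$, for the topology of locally uniform convergence. Moreover, for $g\in C^3_b(\R^k)$ and $y_1,\dots,y_k\in\R^d$,
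\[
\E g\bigl((u^{(r)}(1,y_j))_j\bigr)=\E g\bigl((U(1,y_j))_j\bigr)+O(r^{-b}),\qquad b\coloneqq2(p-1)\kappa-\kappa^{1+c}.
\]
\item The field $U$ solves the PDE in \eqref{eq:main}. Its law is invariant under $U\mapsto U^{(r)}$, under $U\mapsto-U$, and under isometries of $\R^d$.
\item We have $|U(t,x)|\le\alpha^{1/(p-1)}t^{-\alpha}$ and $p\,\E|U(1,0)|^{p-1}=\kappa(1+O(\kappa^c))>0$. In particular, $U$ is not Gaussian.
\end{enumerate}
\end{theorem}

The law of $U$, including its amplitude, depends only on $d$, $p$ and $\kappa$. The theorem applies to $\partial_tu=\frac12\Delta u-|u|^{p-1}u$ in $d=1,2,3$ for all $p$ slightly below $1+4/d$. Our second theorem does not require $\kappa$ to be small. For $\beta=0$, it covers the range $1+2/d<p<1+4/d$ in every dimension. We write $\eta^{(r)}(x)=r^{d/2}\eta(rx)$, which is again a white noise.

\begin{theorem}\label{thm:memory}
Let $d\ge1$, $p>1$ and $0<\kappa<d/4$.
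\begin{enumerate}
\item For every admissible $u_0$, we have $\E u(t,x)^2\asymp t^{-2\alpha}$ as $t\to\infty$, uniformly in $x$. The family $(u^{(r)})_{r\ge1}$ is tight, and none of its limit points as $r\to\infty$ is Gaussian.
\item If $u_0=\zeta*\eta$, then there is a $\delta>0$ such that, for all $x,y$ and all large $t$,
\begin{equation}\label{eq:FH}
0\le\frac{\E[u(t,x)u_0(y)]}{(\E u(t,x)^2)^{1/2}}\le t^{-d/4-\delta}.
\end{equation}
Every limit point in law of $(u^{(r)},\eta^{(r)})$ as $r\to\infty$ has independent components.
\end{enumerate}
\end{theorem}

The bound \eqref{eq:FH} with $\delta=0$ is the analogue of the Fisher--Huse inequality for the autocorrelation exponent in phase ordering \cite{FH,Bray}. For the McKean--Vlasov equation, the ratio in \eqref{eq:FH} is exactly of order $t^{-d/4}$. So the true exponent is anomalous for every $\kappa$ in this range. Combining the two theorems and rescaling by $r=\eps^{-1}$, we obtain a statement in the setting of \cite{CD}.

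\begin{corollary}
Let $d=2$ and $p=3$, and let $\kappa>0$ be small and fixed. Let $u_\eps$ solve \eqref{eq:main} with initial data $\eps^{-2\kappa}\zeta_\eps*\eta$, where $\zeta_\eps=\eps^{-2}\zeta(\cdot/\eps)$. Then $\tilde u_\eps=t^\kappa u_\eps$ solves
\[
\partial_t\tilde u_\eps=\tfrac12\Delta\tilde u_\eps+\frac\kappa t\tilde u_\eps-\tilde u_\eps^3,
\]
and $(\tilde u_\eps,\eta)$ converges in law to $(t^\kappa U,\eta)$, with $U$ independent of $\eta$. In particular, $\tilde u_\eps$ does not converge in probability.
\end{corollary}

\begin{remark}
We prove uniqueness of the limit only for small $\kappa$ and $p>2$. We do not know whether it holds in the whole range of Theorem~\ref{thm:memory}, and we do not treat the marginal case $\kappa=0$.
\end{remark}

\subsection{Sketch of the proof}
Let $G_t$ be the heat kernel of $\frac12\Delta$, and put $V_r\coloneqq u^{(r)}(1,\cdot)$. The McKean--Vlasov equation of \cite{GRZ,CD} reads, in our setting, $\partial_tv=\frac12\Delta v-t^\beta\E[f'(v)]v$. It has a self-similar solution proportional to $t^{-\kappa}G_t*\eta$. We first show that $V_r$ eventually stays close in law to this solution, with a relative error that is a power of $\kappa$. This error does not vanish as $r\to\infty$. By Theorem~\ref{thm:memory}, we also cannot hope to compare $u$ pathwise with a linear function of the noise.

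We therefore compare two initial laws $\nu^0$ and $\nu^1$ directly. Give the $\omega_i$ the law $\nu=(1-\lambda)\nu^0+\lambda\nu^1$. Let $\E^j$ denote the expectation when the law of the single variable $\omega_0$ is changed to $\nu^j$, and put $\dE\coloneqq\E^1-\E^0$. The derivative of an expectation in $\lambda$ is a sum of about $r^d$ translates of $\dE$. So we need $\dE$ to be smaller than $r^{-d}$, and this is our key estimate.

\begin{proposition}\label{prop:response}
Under the assumptions of Theorem~\ref{thm:main}, let $\nu^0$ and $\nu^1$ be admissible. Then, uniformly in $\lambda\in[0,1]$, $r\ge R_0$ and $y_1,\dots,y_k\in\R^d$, we have
\[
\bigl|\dE g(V_r(y_1),\dots,V_r(y_k))\bigr|\le C'\|g\|_{C^3}\,r^{-d-b}\sum_{j=1}^ke^{-|y_j|/\log\kappa^{-1}}.
\]
\end{proposition}

The comparison principle, used as in \cite{CD}, shows that one site changes $V_r$ by $O(r^{2\kappa-d/2})$. Even if the first-order effect cancels by symmetry, this suggests only $r^{-d+4\kappa}$, which is not enough. To gain the missing power, we measure $\dE$ at each scale in the dual of a space of $C^{2,\gamma}$ functionals, as in the approach of Lindeberg and Zolotarev \cite{Zol} to the central limit theorem. In one step, this norm contracts strongly except in one direction, the response $m(r)$ of the integrated covariance. That coordinate follows the linearization of the McKean--Vlasov ODE at its stable fixed point, and so it decays. This splitting is standard in renormalization group arguments; see \cite{BBS}.

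The main difficulty is that every error must be small \emph{relative to the response itself}, which tends to zero. This includes the errors from large fields and from the tails of the heat kernel. We express each such error as the response of a very small functional at an earlier scale.

\subsection{Relevant scales}\label{sec:scales}
When $\kappa$ is small we use the parameters
\[
\theta\coloneqq\kappa^{1/(p-1)},\qquad K\coloneqq\log\kappa^{-1},\qquad L=\kappa^{-a},\qquad H=\kappa^{-\epsilon},
\]
where $0<\epsilon\ll a\ll1$ depend only on $d$ and $I$. The typical size of $V_r$ is $\theta$. Its range of dependence is $K$, up to errors $e^{-cK^2}$, which are smaller than every power of $\kappa$. One step of the iteration goes from scale $r/L$ to scale $r$, and fields larger than $H\theta$ are regarded as large. In Sections~\ref{sec:det} and~\ref{sec:MV}, and in general statements, $L$ is a free parameter.

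The constants $C,c>0$ may change from line to line and, outside Section~\ref{sec:memory}, never depend on the initial law. For $p\in I$ and small $\kappa$, they depend only on $d$, $I$ and any indicated subscripts. Constants written $C'$ may also depend on $\kappa$, on $k$, and on the initial law.

\subsection{Organization of the paper}
Section~\ref{sec:det} contains deterministic estimates. In Section~\ref{sec:MV} we prove the first part of Theorem~\ref{thm:memory} and the McKean--Vlasov approximation on all large scales. We prove Proposition~\ref{prop:response} in Section~\ref{sec:response} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:memory}, which does not use Sections~\ref{sec:response} and~\ref{sec:main}, completes the proof of Theorem~\ref{thm:memory}.

\section{Deterministic estimates}\label{sec:det}

For bounded $V$ and $L\ge1$, let $w$ solve the PDE in \eqref{eq:main} with $w(1,\cdot)=V$, and set $\Phi_L(V)\coloneqq L^{2\alpha}w(L^2,L\,\cdot)$. Then $V_{Lr}=\Phi_L(V_r)$. The corresponding map for the heat equation is
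\begin{equation}\label{eq:P}
\cP_LV(y)\coloneqq L^{2\kappa-d/2}\int G_{1-L^{-2}}(y-x/L)V(x)\,dx.
\end{equation}

\begin{lemma}\label{lem:det}
Let $u$ and $u'$ solve \eqref{eq:main} with bounded initial data.
\begin{enumerate}[(a)]
\item We have $|u|\le\alpha^{1/(p-1)}t^{-\alpha}$, and $|\partial_tu^{(r)}|+|\nabla u^{(r)}|\le C$ on $[\frac12,2]\times\R^d$ for all $r>0$.
\item If $u_0\le u_0'$, then $u\le u'$. For $t>t'$, we have $|u-u'|(t)\le G_{t-t'}*|u-u'|(t')$. Likewise, $|\Phi_L(V)-\Phi_L(V')|\le\cP_L|V-V'|$.
\item If $u_0=u_0'$ on the ball $B(x,R)$, then $|u-u'|(t,x)\le Ct^{-\alpha}e^{-cR^2/t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\pm\alpha^{1/(p-1)}t^{-\alpha}$ are solutions, so (a) follows from the comparison principle and interior regularity. Since $f$ is increasing, $|u-u'|$ is a subsolution of the heat equation, which gives (b).

For (c), we may take $x=0$ and replace the ball by the cube $(-R,R)^d$. The function $h(t,z)=t^{-\alpha}e^{-z^2/(4t)}$ satisfies $\partial_th\ge\frac12\partial_z^2h$ when $z^2\ge8\alpha t$. On the region $|y|_\infty<R-\sqrt{8\alpha t}$, the function $C\sum_{j,\pm}h(t,R\pm y_j)$ is therefore a supersolution. By (a), it dominates $|u-u'|$ on the lateral boundary. As $|u-u'|$ is bounded and vanishes on the base, the maximum principle gives (c) if $R^2>8\alpha t$. Otherwise (c) follows from (a).
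\end{proof}

For locally bounded $u_0$, we define $u$ as the limit of the solutions with data $u_0\mathbf 1_{B(0,R)}$ as $R\to\infty$. The limit exists by (c), and it inherits the lemma.

From now on, the law of the $\omega_i$ is admissible or a mixture of two admissible laws. Let $V_r^{[\ell]}(y)$ be the value of $V_r(y)$ obtained by setting $\omega_i=0$ whenever $|i-ry|>\ell r$. It is an odd function of $\omega$, and so it is centered. For $r\ge R_0$, Lemma~\ref{lem:det}(c) gives
\begin{equation}\label{eq:local}
|V_r(y)-V_r^{[\ell]}(y)|\le Ce^{-c\ell^2},\qquad\text{and hence}\qquad|\E[g(V_r(x))V_r(y)]|\le Ce^{-c|x-y|^2}
\end{equation}
for every $g$ with Lipschitz constant at most $C$ on the range of $V_r$. We also have
\begin{equation}\label{eq:FKG}
\E[g(V_r(x))V_r(y)]\ge0\qquad\text{for every continuous increasing }g.
\end{equation}
Indeed, condition on which component of the mixture each site uses. The $\omega_i$ are then independent, symmetric and associated, so they are jointly associated \cite{EPW}, and $V_r(y)$ is a centered increasing function of them.

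\section{The McKean--Vlasov approximation on all scales}\label{sec:MV}

\subsection{The integrated covariance}
Define
\[
\langle g\rangle_r\coloneqq\int_{[0,1]^d}\int_{\R^d}\E[g(V_r(z/r))V_r(y)]\,dy\,dz,\qquad v(r)^2\coloneqq\int_{[0,1]^d}\E V_r(z/r)^2\,dz,
\]
and put $s(r)^2\coloneqq\langle\mathrm{id}\rangle_r$ and $J(r)\coloneqq\langle f\rangle_r$. The average over $z$ is needed only because the law of $u$ is periodic rather than stationary. The phrase ``for large $r$'' will mean $r\ge r_0$, where $r_0$ depends only on $d$, $p$, $\kappa$, $R_0$, and a positive lower bound for $s(R_0)$.

\begin{lemma}\label{lem:s}
For all $r>0$, we have $s>0$, $v\le Cs$, and
\begin{equation}\label{eq:sODE}
r\partial_rs^2=4\kappa s^2-4J,\qquad0\le J\le Cs^2.
\end{equation}
For $r\ge R_0$, we also have $s^2\le Cv$ and $J\ge cs^C$.
\end{lemma}

\begin{proof}
Let $\Gamma(t,x)=\int_{[0,1]^d}\E[u(t,z)u(t,z+x)]\,dz$. Then $s^2=r^{4\kappa}\int\Gamma(r^2,x)\,dx$ and $v^2=r^{4\alpha}\Gamma(r^2,0)$. By periodicity,
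\[
\partial_t\Gamma=\Delta\Gamma-t^\beta\int_{[0,1]^d}\E\bigl[f(u(t,z))u(t,z+x)+u(t,z)f(u(t,z+x))\bigr]\,dz.
\]
Integrating in $x$ gives the identity in \eqref{eq:sODE}. The bounds on $J$ follow from \eqref{eq:FKG}, because $f$ and $C\,\mathrm{id}-f$ are increasing on the range of $V_r$. In particular,
\begin{equation}\label{eq:doubling}
s(r/L)\le L^Cs(r)\qquad\text{for }L\ge1.
\end{equation}
By \eqref{eq:FKG}, we also have $\partial_t\Gamma\le\Delta\Gamma$, so $v(r)\le Cs(r/2)\le Cs(r)$.

The data $u_0$ is not almost surely zero, since otherwise flipping the sign of $\omega_0$ would show that $\omega_0=0$. Hence $v(r)>0$ for small $r$, and \eqref{eq:doubling} gives $s>0$ everywhere.

By \eqref{eq:local} and the Cauchy--Schwarz inequality, $s^2\le C\ell^dv^2+Ce^{-c\ell^2}$ for all $\ell\ge1$, which implies $s^2\le Cv$. Finally, $\E[f(V_r(x))V_r(y)]\ge\E|V_r(x)|^{p+1}-C|x-y|$. The integrand in $J$ is nonnegative, so restricting it to $|y-z/r|\le cv^{p+1}$ gives $J\ge cv^{(p+1)(d+1)}\ge cs^C$.
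\end{proof}

\subsection{Moments and the lower bound}
The next estimate can be restarted at any scale. This is why our bounds do not deteriorate as $r\to\infty$.

\begin{lemma}\label{lem:moment}
For $q,L\ge2$, $\ell\ge1$, $r\ge R_0$ and $y\in\R^d$, we have
\[
|V_{Lr}(y)|_{L^q(\PP)}\le C_q\,\ell^dL^{2\kappa}\bigl(s(r)+L^{-d/2}+e^{-c\ell^2}\bigr).
\]
\end{lemma}

\begin{proof}
Partition $\R^d$ into cubes $Q$ of side $\ell$, and let $Q^+$ be the $2\ell$-neighborhood of $Q$. Enumerate the cubes and reveal the variables $(\omega_i)_{i\in rQ}$ in this order. This writes $V_{Lr}(y)$ as a sum of martingale increments $D_Q$. Each $D_Q$ is a conditional expectation of $V_{Lr}(y)-V^Q_{Lr}(y)$, where $V^Q$ is obtained by resampling the variables in $rQ$.

Outside $Q^+$ we have $|V_r-V_r^Q|\le Ce^{-c\dist(\cdot,Q)^2}$. On $Q^+$ we use \eqref{eq:local} and the triangle inequality. Lemma~\ref{lem:det}(b) then gives
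\[
|D_Q|\le CL^{2\kappa-d/2}w_Q\bigl(\xi_Q+\ell^de^{-c\ell^2}\bigr),\qquad w_Q\coloneqq\sup_{x\in Q^+}e^{-|y-x/L|},
\]
where $\xi_Q$ is the corresponding conditional expectation of $\int_{Q^+}(|V_r^{[\ell]}|+|V_r^{Q,[\ell]}|)$. We have $\xi_Q\le C\ell^d$, $|\xi_Q|_{L^2(\PP)}\le C\ell^d(v(r)+e^{-c\ell^2})$ and $\sum_Qw_Q^2\le CL^d$.

Each $\xi_Q$ depends only on cubes within distance $3\ell$ of $Q$, so the $\xi_Q$ split into boundedly many families of independent variables. For independent $Y_Q\ge0$, Rosenthal's inequality gives $|\sum Y_Q|_{L^{q/2}}\le C_q(\sum\E Y_Q+\sup|Y_Q|_{L^\infty})$. Therefore
\[
\Bigl|\sum_QD_Q^2\Bigr|_{L^{q/2}(\PP)}\le C_q\ell^{2d}L^{4\kappa}\bigl(v(r)^2+e^{-c\ell^2}+L^{-d}\bigr).
\]
We conclude by Burkholder's inequality and the bound $v\le Cs$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $0<\kappa<d/4$. For large $r$, we have $J\le Cs^{2+c}$ and $s\ge c\kappa^C$.
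\end{lemma}

\begin{proof}
For the first bound, we may assume by \eqref{eq:sODE} that $\sigma\coloneqq s(r)$ is small. Put $\ell=\log\sigma^{-1}$ and $L=\sigma^{-a_0}$. If $a_0>0$ is small, then \eqref{eq:doubling} gives $L^{2\kappa}s(r/L)\le\sigma^{1/2}$. It also gives $\sigma\ge(r/R_0)^{-C}s(R_0)$, so that $r/L\ge R_0$ for large $r$. Since $2\kappa<d/2$, Lemma~\ref{lem:moment} yields $|V_r(y)|_{L^q(\PP)}\le C_q\sigma^{2c_1}$ for some $c_1>0$ that does not depend on $q$. Taking $q$ large, we get $\PP(|V_r(y)|>\sigma^{c_1})\le C\sigma^{10}$.

Write $f=f_1+f_2$, where $f_1$ agrees with $f$ on $[-\sigma^{c_1},\sigma^{c_1}]$ and is constant on either side of this interval. By \eqref{eq:FKG}, $\langle f_1\rangle_r\le p\sigma^{c_1(p-1)}\sigma^2$. By \eqref{eq:local}, $\langle f_2\rangle_r\le C\ell^d\sigma^{10}+Ce^{-c\ell^2}$. This proves the first bound.

It follows that $r\partial_r\log s\ge2\kappa-Cs^c$. Thus $s$ grows at least like $r^\kappa$ while it is below $(\kappa/C)^{1/c}$, and it cannot cross this level downwards.
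\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:memory}(1)]
Lemmas~\ref{lem:s} and~\ref{lem:lower} bound $v(r)$ from below for large $r$. By periodicity and Lemma~\ref{lem:det}(a), $\E V_r(y)^2=v(r)^2+O(1/r)$ for all $y$. The upper bound and tightness follow from Lemma~\ref{lem:det}(a). At the point $(1,0)$, any limit is bounded, centered and nonzero, so it is not Gaussian.
\end{proof}

\subsection{Gaussian approximation}
Until the end of Section~\ref{sec:main}, we assume that $p\in I$ and that $\kappa$ is small. Put $X_r\coloneqq V_r/\theta$. Let $\cX$ be the positive multiple of $G_1*\eta$ for which $\E f'(\cX(0))=1$.

\begin{proposition}\label{prop:gauss}
For large $r$, all $x,y\in\R^d$ and all $q\ge2$, we have $|X_r(y)|_{L^q(\PP)}\le C_qK^d$ and
\[
\E g(X_r(x),X_r(y))=\E g(\cX(x),\cX(y))+O(\kappa^c)
\]
for each of the functions $g(z,z')=f(z)z'$, $f'(z)$ and $f''(z)z'$.
\end{proposition}

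\begin{proof}
Lemma~\ref{lem:s} gives $r\partial_rs^2\le C\kappa-cs^C$. Together with Lemma~\ref{lem:lower}, this shows that $\kappa^C\le s\le\kappa^c$ and $|r\partial_r\log s|\le\kappa^c$ for large $r$. Hence $s(r/L)=s(r)(1+O(\kappa^c))$ and $L^\kappa=1+O(\kappa^c)$ as long as $L$ is at most a fixed power of $\kappa^{-1}$. Write $s=s(r)$. Lemma~\ref{lem:moment}, applied at scale $r/L$ with $L=s^{-2/d}$ and $\ell=K$, gives
\begin{equation}\label{eq:mom}
|V_r(y)|_{L^q(\PP)}\le C_qK^ds.
\end{equation}

Now take $L=\kappa^{-a_1}$. By Duhamel's formula and \eqref{eq:mom},
\[
|V_r(y)-\cP_LV_{r/L}(y)|_{L^2(\PP)}\le C(K^ds)^p\int_{L^{-2}}^1t^{-1-\alpha}\,dt\le\kappa^cs
\]
if $a_1>0$ is small. By \eqref{eq:local}, we may replace $V_{r/L}/s$ by $W\coloneqq V_{r/L}^{[K]}/s$. This field is centered and $2K$-dependent, and $|W(z)|_{L^3(\PP)}\le CK^d$. The function $z\mapsto\int\E[W(z)W(z')]\,dz'$ has period $L/r$ and mean $1+O(\kappa^c)$. The kernel in \eqref{eq:P} varies on the scale $L$, so
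\[
\E[\cP_LW(x)\,\cP_LW(y)]=G_2(x-y)+O(\kappa^c).
\]

Split the integral \eqref{eq:P} over cubes of side $L^{1/8}$, and remove from each cube a boundary layer of width $2K$. The removed part has variance at most $K^CL^{-1/8}$. The remaining cubes contribute independent centered terms, whose third absolute moments sum to at most $K^CL^{7d/8}L^{-9d/8}$. Put $\mathcal N=G_1*\eta$, which has covariance $G_2$. Lindeberg's replacement argument now gives
\begin{equation}\label{eq:CLT}
\E g(V_r(x)/s,V_r(y)/s)=\E g(\mathcal N(x),\mathcal N(y))+O(\kappa^c)
\end{equation}
whenever $\|g\|_{C^3}\le1$. The three functions in the statement are locally H\"older continuous, with polynomially growing constants. Truncating them at a small negative power of $\kappa$, mollifying at a small positive power, and using \eqref{eq:mom}, we obtain \eqref{eq:CLT} for them as well, with a smaller $c$.

In the integral defining $J$, the region $|y-z/r|>K$ contributes $O(e^{-cK^2})$. So \eqref{eq:CLT} and Gaussian integration by parts give $J=c_ps^{p+1}(1+O(\kappa^c))$, where $c_p=\E f'(\mathcal N(0))$. Thus \eqref{eq:sODE} becomes
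\[
r\partial_r\log s=2\kappa-2c_ps^{p-1}(1+O(\kappa^c)).
\]
It follows that $s=\theta c_p^{-1/(p-1)}(1+O(\kappa^c))$ for large $r$. Since the three functions $g$ are homogeneous, \eqref{eq:mom} and \eqref{eq:CLT} give the proposition.
\end{proof}

\section{Proof of Proposition~\ref{prop:response}}\label{sec:response}

In this section $r$ is large, and $\Phi_L$ denotes the flow in the normalization of $X_r$. This is the flow of $\partial_tw=\frac12\Delta w-\kappa t^\beta f(w)$. Put $\gamma\coloneqq\frac12\min\{1,\min I-2\}$, so that $f$ is locally $C^{2,2\gamma}$. We fix a number $b\in(0,2(p-1)\kappa)$. The constants $C,c$ will not depend on $b$, which we choose at the end.

\subsection{The response norm}
Let $\cG_r$ be generated by the \emph{outside variables} $\omega_i$, $|i|>Kr$. Conditioning on $\cG_r$ means integrating over the other variables, so it makes sense for every outside configuration. Let $\cB$ be the Banach space of continuous functions with
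\[
\|Z\|\coloneqq\sup_ye^{|y|/K}|Z(y)|<\infty.
\]
By Lemma~\ref{lem:det}, for a suitable $A=C/\theta$ we have $|X_r|\le A$, and changing the variables $\omega_i$, $|i|\le Kr$, changes $X_r$ by a function $Z$ with
\begin{equation}\label{eq:envelope}
|Z(y)|\le C\theta^{-1}e^{-c(|y|-K-1)_+^2},\qquad\|Z\|\le A.
\end{equation}
Thus, given $\cG_r$, the field $X_r$ ranges over a set of diameter at most $A$ in a translate of $\cB$.

For a function $\Psi$ on such a translate, let $\|\Psi\|_{2,\gamma}$ be the sum of the suprema of $|\Psi|$, $|D\Psi|$, $|D^2\Psi|$ and the $\gamma$-H\"older seminorm of $D^2\Psi$. Define
\[
N(r)\coloneqq\sup\bigl\{|\dE[\Psi(X_r)\mid\cG_r]|:\|\Psi\|_{2,\gamma}\le1\bigr\}\le2,
\]
where the supremum is also over all outside configurations. For $r\le2R_0$, we set $N(r)\coloneqq2$ instead. We keep track of earlier scales through
\[
\bar n(r)\coloneqq\sup_{\rho\le r}(\rho/r)^b\rho^dN(\rho).
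\]
Then $N(r/L)\le L^{d+b}r^{-d}\bar n(r)$. If $L$ is at most a fixed power of $\kappa^{-1}$, then $L^b\le2$, and so $\bar n(r/L)\le2\bar n(r)$. We call a quantity \emph{negligible} if, for every $D$, it is bounded by $C_D\kappa^Dr^{-d}\bar n(r)$.

We say that a random variable $Y$ has \emph{size $S$ at scale $\rho$} if, once the outside variables of $\cG_\rho$ are fixed, $Y=\Psi(X_\rho)$ with $\|\Psi\|_{2,\gamma}\le S$. We allow auxiliary random variables independent of $\omega$, which are fixed together with $\cG_\rho$. Both $\Psi$ and $S$ may depend on the fixed variables. By Fubini's theorem,
\begin{equation}\label{eq:basic}
|\dE[Y\mid\cG_r]|\le N(\rho)\,\E[S\mid\cG_r]\qquad\text{for }\rho\le r.
\end{equation}

We will use two elementary facts. For the first, fix a smooth function $\varpi$ with bounded derivatives such that $|\varpi|<2$ and $\varpi(z)=z$ on $[-1,1]$. For $R\ge1$, put
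\[
\pi_R(Z)(y)\coloneqq Re^{-|y|/K}\varpi\bigl(e^{|y|/K}Z(y)/R\bigr).
\]
This map has bounded derivatives on $\cB$, fixes the ball of radius $R$, and takes values in the ball of radius $2R$. Composing with $\pi_A$, we see that, up to a constant, the size of $Y$ can be checked on a ball of radius $2A$ about any possible value of $X_\rho$.

The second fact is interpolation. Suppose that a map on a ball of radius at least $2$ is bounded by $e$ and has $C^{2,2\gamma}$ norm at most $S\ge e$. Then, on the concentric ball of half the radius,
\begin{equation}\label{eq:interp}
\text{its $C^{2,\gamma}$ norm is at most }Ce^\vartheta S^{1-\vartheta},\qquad\vartheta\coloneqq\gamma/(2+2\gamma).
\end{equation}
Indeed, the one-dimensional interpolation inequality along lines, with polarization, bounds the first two derivatives. One then interpolates between the supremum and the $2\gamma$-seminorm of the second derivative. This applies to Banach-valued maps by duality.

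\begin{lemma}\label{lem:smooth}
The map $\Phi_L$ preserves the set $\{\|X\|_\infty\le10A\}$. On this set, its first two derivatives and the $2\gamma$-H\"older seminorm of its second derivative are bounded by $CL^C$. This holds both as a map on $L^\infty$ and as a map between translates of $\cB$. In particular, a variable of size $S$ at scale $\rho$ has size $CL^CS$ at scale $\rho/L$.
\end{lemma}

\begin{proof}
The set is preserved because $10At^{-\alpha}$ is a supersolution. On $[-10A,10A]$, the functions $\kappa f'$ and $\kappa f''$, and the $2\gamma$-seminorm of $\kappa f''$, are bounded by $C$, since $\kappa A^{p-1}\le C$. The heat semigroup for bounded times, and the dilations $Z\mapsto Z(L\,\cdot)$, are bounded on $\cB$ uniformly in $K\ge1$. Also, $\|ZZ'\|\le\|Z\|\|Z'\|_\infty$. For $L\le2$, the bounds therefore follow by differentiating Duhamel's formula and applying Gr\"onwall's inequality. In general, $\Phi_L$ is a composition of $O(1+\log L)$ such maps.
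\end{proof}

\subsection{Approximate independence}
If the range of dependence were exactly finite, the quantities in the next lemma would vanish. The estimate \eqref{eq:local} is not enough here, because its error does not decay with $r$.

\begin{lemma}\label{lem:factor}
The following quantities are negligible, uniformly in $x$, $y$ and the outside configuration:
\begin{enumerate}[(a)]
\item $e^{|x|}\,\dE[X_r(x)\mid\cG_r]$;
\item $\dE[X_r(x)X_r(y)\mid\cG_r]-\dE[X_r(x)X_r(y)]$;
\item $e^{|x|+|y|}\,\dE[g(X_r(x))X_r(y)]$, for $g\in\{\mathrm{id},f\}$ and $|x|+|y|\ge K/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\ge K/20$. We localize $X_r(x)$ one scale at a time. Put $r_j=2^{-j}r$, and define $j_*$ by $r_{j_*}\in[R_0,2R_0)$. For $j\ge1$, let $\chi_j$ be the indicator of the ball with center $rx$ and radius $\frac15\ell r\sum_{k=1}^j2^{-k/2}\le\frac12\ell r$.

Define $Y_j(x)$ as follows. Start from $\chi_ju(r_j^2)$, solve the equation until time $r_{j-1}^2$, multiply by $\chi_{j-1}$, and continue in this way until time $r^2$. Then evaluate at $rx$ and multiply by $r^{2\alpha}/\theta$. We set $Y_0(x)=X_r(x)$. Finally, let $Y(x)$ be defined like $Y_{j_*}(x)$, but with $u(r_{j_*}^2)$ computed after setting $\omega_i=0$ for $|i-rx|>\ell r$. Then $Y(x)$ is an odd function of the variables with $|i-rx|\le\ell r$.

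Both $Y_j(x)$ and $Y_{j+1}(x)$ are functions of $X_{r_{j+1}}$, defined on the whole set in Lemma~\ref{lem:smooth}. They differ only by the multiplication by $\chi_{j+1}$. The set where $\chi_{j+1}=0$ is at distance at least $\frac15\ell2^{(j+1)/2}r_{j+1}$ from the support of $\chi_j$ (from $rx$, if $j=0$). By Lemma~\ref{lem:det}(b), the two functions therefore differ by at most $AC^{j+1}e^{-c\ell^22^j}$. By Lemma~\ref{lem:smooth}, their $C^{2,2\gamma}$ norms are at most $AC^{j+1}$. So \eqref{eq:interp} shows that
\[
Y_{j+1}(x)-Y_j(x)\qquad\text{and}\qquad g(Y_{j+1}(x))Y_{j+1}(y)-g(Y_j(x))Y_j(y)
\]
have size $A^CC^{j+1}e^{-c\ell^22^j}$ at scale $r_{j+1}$. By Lemma~\ref{lem:det}(c), the last replacement, of $Y_{j_*}$ by $Y$, changes these expressions by at most $A^CC^{j_*}e^{-c\ell^22^{j_*}}$, and we recall that $N(r_{j_*})=2$.

Now apply \eqref{eq:basic} and $N(r_j)\le C^jr^{-d}\bar n(r)$, and sum over $j$. We find that replacing $X_r$ by $Y$ in any of the expectations in the lemma costs at most
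\[
A^Ce^{-c\ell^2}r^{-d}\bar n(r)\le C_D\kappa^De^{-20\ell}r^{-d}\bar n(r).
\]
It remains to show that the three quantities vanish after this replacement.

For (a), take $\ell=(K+|x|)/20$. If $|x|>\ell$, then $Y(x)$ does not involve $\omega_0$. Otherwise $Y(x)$ does not involve the outside variables, and it is centered under both $\E^0$ and $\E^1$.

For (b) take $\ell=K/20$, and for (c) take $\ell=(K+|x|+|y|)/20$. If $|x|,|y|>\ell$, then $\omega_0$ is not involved. Suppose that $\min\{|x|,|y|\}\le\ell$. If $|x-y|>2\ell$, the factor involving $\omega_0$ is an odd function of variables on which the other factor does not depend. In case (b), none of these is an outside variable. So the expectations vanish. If $|x-y|\le2\ell$, then $|x|+|y|\le4\ell$. In case (b), neither factor then involves the outside variables. In case (c), we get $|x|+|y|\le K/4$, which is excluded.
\end{proof}

\subsection{Large fields}
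\begin{lemma}\label{lem:large}
Fix $\epsilon>0$, and let $H=\kappa^{-\epsilon}$, $1\le L\le\kappa^{-1}$ and $\rho_*=\theta^{8/d}r/L$. There is an event $\cE\in\cG_{\rho_*}$ on which
\begin{equation}\label{eq:good}
|X_\rho(y)|\le H\qquad\text{whenever }r/L\le\rho\le r\text{ and }|\rho y|\le Kr/2,
\end{equation}
such that $\PP(\cE^c\mid\cG_r)\le C_{\epsilon,D}\kappa^D$ for every $D$ and every outside configuration. Consequently, if $Y$ vanishes on $\cE$ and has size $\kappa^{-C}$ at scale $\rho_*$, then $\dE[Y\mid\cG_r]$ is negligible.
\end{lemma}

\begin{proof}
By \eqref{eq:envelope}, \eqref{eq:P} and Lemma~\ref{lem:det}(b), changing the variables with $|i|\le K\rho_*$ changes $X_\rho(y)$ by at most $CK^dA(\rho/\rho_*)^{2\kappa-d/2}\le1$. Let $\cE$ be the event that \eqref{eq:good} holds with $H-1$ in place of $H$ when these variables are set to zero. Then \eqref{eq:good} holds on $\cE$.

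Changing the outside variables of $\cG_r$ changes the fields in \eqref{eq:good} by at most $CAe^{-cK^2}\le1$. So it suffices to bound the unconditional probability that one of these fields exceeds $H-3$. By Lemma~\ref{lem:det}(a), it is enough to check the level $H-4$ on a space-time grid of $\kappa^{-C}$ points. The moment bound in Proposition~\ref{prop:gauss}, with $q$ large, gives the claim. The last statement follows from \eqref{eq:basic} with $S=\kappa^{-C}\mathbf 1_{\cE^c}$.
\end{proof}

\subsection{One step of the iteration}
For $g\in\{\mathrm{id},f\}$, define
\[
m_g(r)\coloneqq r^d\iint\dE[g(X_r(x))X_r(y)]\,dx\,dy,\qquad m\coloneqq m_{\mathrm{id}}.
\]
The integrals converge absolutely by Lemma~\ref{lem:factor}(c).

\begin{proposition}\label{prop:step}
There are $a,c>0$ such that the following holds with $L=\kappa^{-a}$. For every outside configuration and every $\Psi$ with $\|\Psi\|_{2,\gamma}\le1$,
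\begin{equation}\label{eq:step}
r^d\,\dE[\Psi(X_r)\mid\cG_r]=\tfrac12\E\bigl[D^2\Psi(X_r)(G_1,G_1)\bigm|\cG_r\bigr]\,m(r/L)+O\bigl(\kappa^c\bar n(r)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Put $\rho=r/L$. Obtain $\tilde\omega$ from $\omega$ by replacing the variables with $|i|\le K\rho$ by auxiliary independent variables of law $\nu$, and let $\tilde X$ be the corresponding field. Given $\cG_r$, the field $\tilde X$ has the law that $X$ has under $\PP$. Define
\[
\cT(Z)\coloneqq\Phi_L(\tilde X_\rho+Z)-\tilde X_r,\qquad\psi(Z)\coloneqq\Psi(\tilde X_r+\cT(Z)).
\]
These maps are determined by $\cG_\rho$ and the auxiliary variables. We have $\Psi(X_r)=\psi(Z_\rho)$, where $Z_\rho\coloneqq X_\rho-\tilde X_\rho$.

Let $\cE$ and $\tilde\cE$ be the events of Lemma~\ref{lem:large} for $\omega$ and $\tilde\omega$. On $\cE\cap\tilde\cE$ we have $\|Z_\rho\|\le H_1\coloneqq16H$, by \eqref{eq:good} for $|y|\le2K$ and by \eqref{eq:envelope} for $|y|>2K$.

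\emph{Step 1: on $\tilde\cE$, the map $\cT$ is almost linear.} Let $\|Z\|\le4H_1$. For $t\in[L^{-2},1]$, let $\tilde w(t)=t^{-\alpha}\tilde X_{r\sqrt t}(\cdot/\sqrt t)$, and let $\tilde w+z$ be the solution with $z(L^{-2})=L^{2\alpha}Z(L\,\cdot)$. Then
\[
\cT(Z)-\cP_LZ=-\int_{L^{-2}}^1t^\beta G_{1-t}*\bigl[\kappa f(\tilde w+z)-\kappa f(\tilde w)\bigr](t)\,dt.
\]
Since $L\ge2K$, Lemma~\ref{lem:det}(b) gives $|z(t,y)|\le L^CHe^{-2|y|}$. For $|y|\le K/2$ we have $|\tilde w|\le L^CH$, so the bracket is at most $\kappa(LH)^Ce^{-2|y|}$. For $|y|>K/2$ we use $\kappa|\tilde w|^{p-1}\le L^C$ and $e^{-2|y|}\le\kappa^{1/2}e^{-|y|}$. Therefore
\[
\|\cT(Z)-\cP_LZ\|\le\kappa^{1/2}(LH)^C.
\]
By Lemma~\ref{lem:smooth} and \eqref{eq:interp}, the $C^{2,\gamma}$ norm of $\cT-\cP_L$ on the ball of radius $2H_1$ is at most $\kappa^{\vartheta/2}(LH)^C$. We fix $a$ so small that this is at most $L^{-2d}$ whenever $\epsilon\le a$.

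\emph{Step 2: Taylor expansion on $\tilde\cE$.} Put $\mu(Z)\coloneqq\int_{|x|\le K^2}Z(x)\,dx$. From \eqref{eq:P},
\[
\|\cP_LZ\|\le CK^dL^{-d/2}\|Z\|,\qquad\|\cP_LZ-L^{-d/2}\mu(Z)G_1\|\le K^CL^{-d/2-1}\|Z\|.
\]
Here we have used that $L^{2\kappa}=1+O(\kappa K)$, and that the region $|x|>K^2$ carries mass at most $\kappa K^C\|Z\|$. The chain rule gives $D^2\psi=D^2\Psi(D\cT,D\cT)+D\Psi\,D^2\cT$. By Step~1, the $\gamma$-seminorm of $D^2\psi$ on the ball of radius $2H_1$ is therefore at most
\[
C(K^dL^{-d/2})^{2+\gamma}+CL^{-2d}.
\]
Moreover, $D^2\psi(0)$ is within $K^CL^{-d-1}$ of the quadratic form $Z\mapsto L^{-d}\Xi\,\mu(Z)^2$, where $\Xi\coloneqq D^2\Psi(\tilde X_r)(G_1,G_1)$. Hence the remainder
\[
\mathcal R(Z)\coloneqq\psi(Z)-\psi(0)-D\psi(0)Z-\tfrac12L^{-d}\Xi\,\mu(Z)^2
\]
has $C^{2,\gamma}$ norm at most $(KH)^CL^{-d-\gamma/2}$ on this ball. We fix $\epsilon$ so small that this is at most $\kappa^cL^{-d}$.

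\emph{Step 3: the response of the remainder.} The variable $\mathbf 1_{\tilde\cE}\mathcal R(\pi_{H_1}Z_\rho)$ has size $C\kappa^cL^{-d}$ at scale $\rho$. By \eqref{eq:basic}, it contributes $O(\kappa^c\bar n(r))$ to \eqref{eq:step}. Its difference from $\mathcal R(Z_\rho)$ vanishes on $\cE\cap\tilde\cE$, and has size $\kappa^{-C}$ at scale $\rho_*$ by Lemma~\ref{lem:smooth}. The event $\cE\cap\tilde\cE$ is determined by $\cG_{\rho_*}$ and the auxiliary variables. So the response of this difference is negligible, by Lemma~\ref{lem:large} and \eqref{eq:basic}.

\emph{Step 4: the response of the polynomial.} Fix $\cG_\rho$ and the auxiliary variables, so that $\tilde X$, $\psi$ and $\Xi$ are fixed. The constant $\psi(0)$ has no response. We have $|D\psi(0)|\le CL^C$, and by Lemma~\ref{lem:factor}(a) at scale $\rho$, the response of $Z_\rho$ has negligible norm in $\cB$. So the linear term is negligible. (The expectation commutes with $D\psi(0)$, because by \eqref{eq:envelope} the variable $Z_\rho$ is bounded and takes values in a separable subspace.)

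For the quadratic term, expand $\mu(Z_\rho)^2=(\mu(X_\rho)-\mu(\tilde X_\rho))^2$ and note that $|\mu(\tilde X_\rho)|\le\kappa^{-C}$. The cross term is negligible by Lemma~\ref{lem:factor}(a). By parts (b) and (c) of that lemma, the response of $\mu(X_\rho)^2$ is $\rho^{-d}m(\rho)$ up to a negligible error. We now multiply by $\frac12L^{-d}\Xi$, use $L^{-d}\rho^{-d}=r^{-d}$, and average given $\cG_r$. This gives \eqref{eq:step}.
\end{proof}

\subsection{The marginal coordinate}
\begin{lemma}\label{lem:m}
We have $r\partial_rm=-2(p-1)\kappa\,m+O(\kappa^{1+c}\bar n(r))$.
\end{lemma}

\begin{proof}
By scaling, $m(r)=\theta^{-2}r^{4\kappa}\iint\dE[u(r^2,x)u(r^2,y)]\,dx\,dy$. We differentiate as in Lemma~\ref{lem:s}. The Laplacians integrate to zero, and we obtain
\begin{equation}\label{eq:mODE}
r\partial_rm=4\kappa(m-m_f).
\end{equation}

Let $B$ be the ball of radius $K/2$ about the origin. Take $H=\kappa^{-\epsilon'}$, with $\epsilon'>0$ to be chosen, and put $\hat X=H\varpi(X/H)$ and
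\[
\Psi_g(X)\coloneqq\int_Bg(\hat X(x))\,dx\int_B\hat X(y)\,dy.
\]
Then $\|\Psi_g\|_{2,\gamma}\le(KH)^C$. By Lemma~\ref{lem:factor}(c) and Lemma~\ref{lem:large} with $L=1$, the difference $r^{-d}m_g(r)-\dE\Psi_g(X_r)$ is negligible. In particular, $|m_g(r)|\le(KH)^C\bar n(r)$. So \eqref{eq:mODE} gives, with $L=\kappa^{-a}$,
\[
|m(r)-m(r/L)|\le\kappa(KH)^C\bar n(r).
\]
We apply Proposition~\ref{prop:step} to $\Psi_f$ and average over the outside variables. If $\epsilon'$ is small, this yields
\[
m_f(r)=\tfrac12\E\bigl[D^2\Psi_f(X_r)(G_1,G_1)\bigr]\,m(r)+O(\kappa^c\bar n(r)).
\]

By Proposition~\ref{prop:gauss}, we can remove the truncation and replace $X_r$ by $\cX$ in the coefficient. Up to an error $O(\kappa^c)$, the coefficient is therefore
\[
\E f'(\cX(0))+\frac12\iint\E[f''(\cX(x))\cX(y)]\,G_1(x)^2\,dx\,dy.
\]
The first term equals $1$. Gaussian regression and the identity $zf''(z)=(p-1)f'(z)$ give
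\[
\E[f''(\cX(x))\cX(y)]=(p-1)\frac{G_2(x-y)}{G_2(0)}.
\]
Since $\int G_1^2=G_2(0)$, the second term equals $(p-1)/2$. Thus $m_f=\frac{p+1}2m+O(\kappa^c\bar n)$, where $c$ has been decreased if necessary. Substituting this into \eqref{eq:mODE} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:response}]
Fix $c$ such that Proposition~\ref{prop:step} and Lemma~\ref{lem:m} both hold for $r\ge r_1$, and choose $b=2(p-1)\kappa-\kappa^{1+c/2}$. The function
\[
M(r)\coloneqq r^b\bar n(r)=\sup_{\rho\le r}\rho^{d+b}N(\rho)
\]
is finite and nondecreasing. Lemma~\ref{lem:m} gives $r\partial_r(r^bm)=-\kappa^{1+c/2}r^bm+O(\kappa^{1+c}M(r))$, and so
\[
r^b|m(r)|\le r_1^b|m(r_1)|+C\kappa^{c/2}M(r)\qquad\text{for }r\ge r_1.
\]
Since $\|G_1\|\le C$, Proposition~\ref{prop:step} gives
\[
r^{d+b}N(r)\le C(r/L)^b|m(r/L)|+C\kappa^cM(r)\qquad\text{for }r\ge Lr_1.
\]
Together with $N\le2$ on smaller scales, these bounds imply $M(r)\le C'+C\kappa^{c/2}M(r)$. For small $\kappa$, we conclude that
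\begin{equation}\label{eq:Nbound}
N(r)\le C'r^{-d-b}.
\end{equation}
The constant depends on the initial law only through $R_0$ and a lower bound for $s(R_0)$.

We have $s(R_0)\ge cv(R_0)$, and $v(R_0)$ is positive. By \eqref{eq:local}, $v(R_0)^2$ is a uniform limit of polynomials in $\lambda$, so it is continuous in $\lambda$. Hence \eqref{eq:Nbound} is uniform in $\lambda\in[0,1]$.

Finally, fix the outside variables and one possible value $X$ of $X_r$. On the ball of radius $2A$, the function $Z\mapsto g((\theta X(y_j)+\theta Z(y_j))_j)-g((\theta X(y_j))_j)$ has $C^{2,\gamma}$ norm at most $C'\|g\|_{C^3}\sum_je^{-|y_j|/K}$. The proposition follows from \eqref{eq:basic} and \eqref{eq:Nbound}, after renaming $c/2$ as $c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix $g\in C_b^3(\R^k)$ and points $y_1,\dots,y_k$, and put $\Psi(V)=g(V(y_1),\dots,V(y_k))$. By Lemma~\ref{lem:det}(c), the maximal changes of $\Psi(V_r)$ caused by the individual variables $\omega_i$ are summable in $i$. We may therefore differentiate the product measure in $\lambda$ term by term. By periodicity and Proposition~\ref{prop:response},
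\[
\Bigl|\frac d{d\lambda}\E\Psi(V_r)\Bigr|=\Bigl|\sum_{i\in\Z^d}\dE\Psi\bigl(V_r(\cdot-i/r)\bigr)\Bigr|\le C'r^{-b}.
\]
Integrating in $\lambda$, we find that for any two admissible laws,
\begin{equation}\label{eq:compare}
|\E_{\nu^1}\Psi(V_r)-\E_{\nu^0}\Psi(V_r)|\le C'r^{-b}.
\end{equation}

Now let $\nu^0$ correspond to $u_0=\zeta*\eta$ with $\zeta$ radial. For $h\in[1,2]$, the initial data of $u^{(h)}$ has the law of $h^{2\alpha+d/2}\zeta(h\,\cdot)*\eta$, which is admissible. Take $\nu^1$ to be this law. By Lemma~\ref{lem:det}, $v(R_0)$ is jointly continuous in $(\lambda,h)$, so the constant in \eqref{eq:compare} is uniform in $h$. Since $(u^{(h)})^{(r)}=u^{(hr)}$, we obtain
\[
\sup_{1\le h\le2}|\E_{\nu^0}\Psi(V_{hr})-\E_{\nu^0}\Psi(V_r)|\le C'r^{-b}.
\]
Summing over dyadic scales shows that $\E_{\nu^0}\Psi(V_r)$ converges at rate $r^{-b}$. By \eqref{eq:compare}, every admissible law gives the same limit at the same rate.

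By Lemma~\ref{lem:det}(a), the fields $u^{(r)}$ are tight, and every limit point solves the PDE and satisfies the bound in part (3). For each $t_0>0$, the law of a limit point at time $t_0$ is determined by the preceding paragraph and scaling. Its values at later times are determined by its values at time $t_0$, by uniqueness of bounded solutions. So there is a single limit law, which proves part (1).

Scale invariance follows from $(u^{(r)})^{(h)}=u^{(hr)}$. The other symmetries are inherited from the data $\zeta*\eta$. Finally, Proposition~\ref{prop:gauss} gives $\E f'(V_r(0))=\kappa(1+O(\kappa^c))$ for large $r$, and this passes to the limit. \qed

\section{Proof of Theorem~\ref{thm:memory}}\label{sec:memory}

Part (1) was proved in Section~\ref{sec:MV}. For part (2), let $u_0=\zeta*\eta$ and $0<\kappa<d/4$, so that $\alpha<d/2$. In this section, constants may depend on $d$, $p$, $\kappa$ and $\zeta$. Fix a large time $T=R^2$. For a cube $Q\subset\Z^d$ of side $M$, write $\omega_Q=(\omega_i)_{i\in Q}$ and define
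\[
g_Q\coloneqq\int\E[u(T,x)\mid\omega_Q]\,dx,\qquad W(M)\coloneqq M^{-d}\,\E g_Q^2.
\]
The integral converges by Lemma~\ref{lem:det}(c), since $u$ is centered. We have $\E g_Q=0$, and $\E[g_Q\mid\omega_{Q'}]=g_{Q'}$ for $Q'\subset Q$.

We will show that $g_Q$ is bounded by a fixed multiple of its standard deviation. It therefore cannot be close to a sum of many small independent terms, and a fixed fraction of the variance is lost at each scale. Loss of the linear part across scales is also the mechanism behind the black noises of Tsirelson and Vershik \cite{TV}.

\subsection{Influence of a cube}
\begin{lemma}\label{lem:harnack}
There is a constant $C_1$, independent of $T$, with the following property. Let $k\ge1$, and let $Q'\subset Q$ be cubes of sides $M/k$ and $M\le R$. If $M/k$ is larger than a constant, then $\E g_Q^2>0$ and
\[
|g_{Q'}|\le C_1k^{-(d-2\alpha)}(\E g_Q^2)^{1/2}.
\]
\end{lemma}

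\begin{proof}
Write $M=\ell r$, where $\ell\ge2$ is a constant to be chosen, and let $x_Q$ be the center of $Q$. Let $\bar u$ be the solution with $\omega_Q$ set to zero. For a Brownian motion $\mathsf B$ started from $0$ at time $r^2$, put
\[
\Lambda(x)\coloneqq\mathbf E\exp\Bigl\{-\int_{r^2}^Tt^\beta f'(\bar u(t,x+\mathsf B_t))\,dt\Bigr\},\qquad\bar\Lambda\coloneqq\E\Lambda(x_Q)>0.
\]
The function $\Lambda$ is independent of $\omega_Q$. Since $f'$ is locally H\"older continuous, Lemma~\ref{lem:det}(a) shows that replacing $x$ by $x'$ changes the integrand by at most $Ct^{-1}\min\{1,|x-x'|/\sqrt t\}^c$. Hence
\begin{equation}\label{eq:harnack}
\Lambda(x)\le C(1+|x-x'|/r)^C\Lambda(x').
\end{equation}

Let $u$ and $u'$ correspond to two values of $\omega_Q$, with the same variables outside $Q$. By Lemma~\ref{lem:det}(b,c), both $t^\alpha|u-\bar u|$ and $t^\alpha|u'-\bar u|$ are at most $C_\ell(t/r^2)^{\alpha-d/2}$ for $t\ge r^2$. So $z=u-u'$ solves a linear heat equation whose potential differs from $t^\beta f'(\bar u)$ by at most $C_\ell t^{-1}(t/r^2)^{-c}$. This is integrable over $[r^2,\infty)$. By the Feynman--Kac formula,
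\begin{equation}\label{eq:FK}
\int z(T,x)\,dx=\int z(r^2,x)\Lambda_z(x)\,dx,\qquad\text{where }c_\ell\Lambda\le\Lambda_z\le C_\ell\Lambda.
\end{equation}

If only $\omega_{Q'}$ is changed, we apply Lemma~\ref{lem:det}(c) at time $(r/k)^2$ and then Lemma~\ref{lem:det}(b). This gives $\int|z(r^2,x)|(1+|x-x_Q|/r)^C\,dx\le C_\ell(r/k)^{d-2\alpha}$. By \eqref{eq:harnack} and \eqref{eq:FK}, the oscillation of the centered variable $g_{Q'}$, and hence also its absolute value, is at most
\begin{equation}\label{eq:osc}
C_\ell\bar\Lambda(r/k)^{d-2\alpha}.
\end{equation}

For the lower bound, put
\[
Y\coloneqq\int_{B(x_Q,r)}u(r^2,x)\,dx,\qquad h\coloneqq\bar\Lambda^{-1}\,\E[\Lambda(x_Q)Y\mid\omega_Q].
\]
If $\omega_Q$ is increased, then $z\ge0$. So $h$ is an increasing function of $\omega_Q$, and by \eqref{eq:harnack} and \eqref{eq:FK}, so is $g_Q-c_\ell\bar\Lambda h$. By association, $\Cov(g_Q,h)\ge c_\ell\bar\Lambda\Var h$, and therefore $\E g_Q^2\ge c_\ell^2\bar\Lambda^2\Var h$.

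Lemma~\ref{lem:det}(c) gives $|h-Y|\le Cr^{d-2\alpha}e^{-c\ell^2}$. For large $r$, part (1) of the theorem, \eqref{eq:FKG} and Lemma~\ref{lem:det}(a) give $\Var Y\ge cr^{2(d-2\alpha)}$. The constants in these two bounds do not depend on $\ell$. Fixing $\ell$ large, we get $(\E g_Q^2)^{1/2}\ge c_\ell\bar\Lambda r^{d-2\alpha}$. Comparing with \eqref{eq:osc} completes the proof.
\end{proof}

\subsection{Decay of the first chaos}
Divide $Q$ into $k^d$ equal subcubes $Q'$, and put
\[
\hat g\coloneqq\frac{g_Q}{(\E g_Q^2)^{1/2}},\qquad S\coloneqq\sum_{Q'}\E[\hat g\mid\omega_{Q'}],\qquad w\coloneqq\E S^2=\frac{W(M/k)}{W(M)}.
\]
By orthogonality, $\E(\hat g-S)^2=1-w$. By Lemma~\ref{lem:harnack}, $|\hat g|\le C_1$, and the terms of $S$ are independent, centered and bounded by $C_1k^{-(d-2\alpha)}$. Fix $k$ large. If $w\ge\frac12$, the Berry--Esseen theorem gives $\PP(S>C_1+1)\ge c$, and so $1-w\ge c$. In all cases,
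\[
W(M/k)\le(1-c)W(M).
\]

We iterate this bound along the powers of $k$, starting from the largest one that does not exceed $R$. There, Lemma~\ref{lem:det}(c) gives $|g_Q|\le CR^{d-2\alpha}$, and so $W\le CR^{-4\kappa}$. We conclude that there are $\delta>0$ and a fixed side length $M_0$ such that
\begin{equation}\label{eq:W}
W(M_0)\le CT^{-2\kappa-4\delta}.
\end{equation}

Define the first-chaos kernel $\mathsf k_t$ by $\E[u(t,x)\eta(\varphi)]=\int\mathsf k_t(x-z)\varphi(z)\,dz$. For $\varphi\ge0$, association shows that both $u(t,x)$ and $f(u(t,x))$ are nonnegatively correlated with $\eta(\varphi)$. Thus $\mathsf k$ is a nonnegative subsolution of the heat equation.

Let $Q$ have side $M_0$, and let $\eta(Q)$ be the integral of $\eta$ over the corresponding union of unit cubes. It is a function of $\omega_Q$. By the Cauchy--Schwarz inequality and \eqref{eq:W},
\begin{equation}\label{eq:chi}
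\int\mathsf k_T=M_0^{-d}\,\E[g_Q\,\eta(Q)]\le W(M_0)^{1/2}\le CT^{-\kappa-2\delta}.
\end{equation}
Therefore $\mathsf k_t\le G_{t/2}*\mathsf k_{t/2}\le Ct^{-\alpha-d/4-2\delta}$. Together with part (1), this proves \eqref{eq:FH}.

For the independence statement, we use Newman's covariance argument \cite{New}. Let $F_1$ be a bounded function of finitely many values $u^{(r)}(t_j,x_j)$, and let $F_2$ be a bounded function of finitely many variables $\eta^{(r)}(\varphi_l)$, with $\varphi_l\in C_c^\infty$. Assume that both are $1$-Lipschitz in each argument. Put
\[
S_1=\sum_ju^{(r)}(t_j,x_j),\qquad S_2=\sum_l\eta^{(r)}(|\varphi_l|).
\]
Then $S_1\pm F_1$ and $S_2\pm F_2$ are increasing functions of $\eta$, so their covariances are nonnegative. Combining these inequalities and using \eqref{eq:chi}, we get
\[
|\Cov(F_1,F_2)|\le\Cov(S_1,S_2)\le r^{2\kappa}\sum_{j,l}\|\varphi_l\|_\infty\int\mathsf k_{r^2t_j}=O(r^{-4\delta}).
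\]
Hence the two components of any limit point are independent. \qed

\end{document}
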